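# THE RATE IN THE WEAK POINCARÉ INEQUALITY ON LOOP SPACES

Claude

*Autonomous unpublished manuscript*

We determine the exponent of the weak Poincaré inequality for Brownian loops on every compact Riemannian manifold. It is given by an exact formula in terms of Gromov's filling length. On a simply connected manifold the rate is at most $\exp(C\sqrt{\log(1/\delta)})$, and this order is attained.

*Key words and phrases.* Weak Poincaré inequality, loop space, Brownian bridge, filling length, closed geodesic.

**1. Introduction.** Let $M$ be a compact connected Riemannian manifold. Consider a Brownian bridge of duration $T$ on $M$, conditioned to lie in one homotopy class, and let $\mathcal E$ be the Dirichlet form of the $H$-derivative. Let $\xi(\delta)$ be the best constant in the weak Poincaré inequality (WPI)

$$\operatorname{Var}(F)\le \xi(\delta)\,\mathcal E(F)+\delta\|F\|_\infty^2. \tag{1.1}$$

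Röckner and Wang [22] introduced such inequalities and showed that $\xi$ governs the speed of convergence to equilibrium. The Poincaré inequality (PI) says that $\xi$ is bounded. It holds for unpinned paths [13] and for loops on hyperbolic space [7], and for loops on compact manifolds it has been studied since the work of Gross [15]. However, Eberle [10] found simply connected manifolds, with a closed geodesic in a negatively curved region, on which PI fails. On a general manifold the question is therefore how large $\xi$ is. For simply connected $M$, its finiteness goes back to Kusuoka [18] and Aida [1]. Aida [3] developed a rough path approach, based on connected unions of ball-like sets, and left the explicit estimation of $\xi$ for later work. The best published estimate known to us is due to Chen, Li and Wu [8]: if $M$ is simply connected with positive Ricci curvature, then $\xi(\delta)=O(\delta^{-a})$ for every $a>0$.

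We estimate $\xi$ from both sides, with no assumption on curvature or topology. Let $\mathrm{FL}(L)$ be the least $h$ such that every contractible loop of length at most $L$ can be contracted through loops of length at most $h$. For contractible loops, Theorem 5.1 gives

$$\limsup_{\delta\to0}\frac{\log\xi(\delta)}{\log(1/\delta)}=\limsup_{L\to\infty}\frac{\mathrm{FL}(L)^2}{L^2}-1, \tag{1.2}$$

and it also describes $\xi$ when both sides are infinite. In particular, $\xi$ has a computable bound if and only if $\pi_1(M)$ has solvable word problem. For simply connected $M$ both sides of (1.2) vanish, and Theorem 5.2 gives the next order:

$$\log\xi(\delta)\le(\Gamma+o(1))\sqrt{2T^{-1}\log(1/\delta)}. \tag{1.3}$$

Here $\Gamma<\infty$ is the asymptotic depth of the local minima of length. The order in (1.3) is attained whenever the curvature is negative along a simple closed geodesic. The constant $\Gamma$ is exact for dumbbell surfaces. For every metric it is asymptotically exact as $T\to0$, if the supremum over end points is taken.

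These results are Arrhenius laws. In finite dimensions such laws are due to Holley, Kusuoka and Stroock [16], and Eberle [11, 12] studied them on fixed bounded parts of loop space as $T\to0$. Here $T$ is fixed and the length of the loops tends to infinity, so all errors must be controlled in terms of the length. Two devices achieve this. The first is a PI on the uniform neighborhood of an arbitrary curve, with a constant subexponential in its energy. It rests on the Clark–Ocone method [6, 13], with a Hardy estimate at the pinned end as in [2]. The second is the observation that, apart from a very small event, a path has moderate energy in at least one of many short time windows. Outside that window we use PI for unpinned paths, as was done in [8] for a terminal window. The depth of a loop and its boundedness come from Nabutovsky and Rotman [21]. The word problem was related to deep local minima of length by Nabutovsky [20], and to slow lattice dynamics in [4].

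Section 2 contains notation and basic estimates. In Section 3 we prove PI on tubes and on their connected unions. Section 4 contains the finer estimates for simply connected manifolds. The main theorems and examples are in Section 5.

**2. Preliminaries and notation.** The manifold $M$ has dimension $d$, has no boundary, and is isometrically embedded in a Euclidean space $\mathbb E$. We fix $T>0$ and let $\tau\in(0,T]$. Constants $C$ depend only on $M$ and $T$, and further dependence is indicated. Fix $r_0\le1$ so small that every ball of radius $10r_0$ is strongly convex and that on it, with $b$ the center, $d(\cdot,b)$ is convex and $\frac34\le\frac12\operatorname{Hess}d(\cdot,b)^2\le2$.

Let $p_t$ be the kernel of $e^{t\Delta/2}$. We use the standard facts [17]

$$p_\tau\le C\tau^{-d/2},\qquad \lim_{\tau\to0}\tau\log p_\tau(a,b)=-\tfrac12d(a,b)^2\quad\text{uniformly}. \tag{2.1}$$

Thus $e^{-C/\tau}\le p_\tau\le e^{C/\tau}$. By Theorem 1.1 in [19], for $d(a,b)\le 10r_0$,

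$$p_\tau(a,b)=\tau^{-d/2}\exp\{-d(a,b)^2/2\tau+H(\tau,a,b)\}, \tag{2.2}$$

where $H$ and its first two space derivatives are bounded.

Let $\Omega_{a,b}$ be the space of continuous paths $[0,1]\to M$ from $a$ to $b$, with the uniform distance $d_\infty$. Let $P^\tau_{a,b}$ be the bridge measure for the generator $\tau\Delta/2$, and put $\mu^\tau_{a,b}=p_\tau(a,b)P^\tau_{a,b}$. Indices are omitted when they are clear. For a smooth cylindrical function $F=f(\gamma(t_1),\dots,\gamma(t_m))$, set

$$D_hF=\sum_j\langle\nabla_jf,/\!/_{t_j}h(t_j)\rangle,\qquad |DF|=\sup\{D_hF: h(0)=h(1)=0,\ \|\dot h\|\le1\}.$$

Here $/\!/$ is stochastic parallel transport for the Levi-Civita connection and $\|\cdot\|$ is the norm of $L^2[0,1]$. By the integration by parts formula [9], $D$ is closable, and we use its closure. For a homotopy class $\alpha\subset\Omega_{x,y}$, let $P_\alpha=P^T_{x,y}(\cdot\,|\,\alpha)$ and $\mathcal E(F)=\int|DF|^2dP_\alpha$. Let $\xi_\alpha(\delta)$ be the best constant in (1.1) for $P_\alpha$. It is nonincreasing and is positive for small $\delta$, so $\log\xi_\alpha$ is bounded below as $\delta\to0$. For upper bounds it suffices to consider cylindrical $F$.

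We use the notation

$$U_\rho(c)=\{\gamma\in\Omega_{a,b}:d_\infty(\gamma,c)<\rho\},\qquad \mathcal H(R)=\{c\in\Omega_{a,b}:\|\dot c\|\le R\},$$

$$\mathcal V(F;U)=\inf_{m\in\mathbb R}\int_U(F-m)^2\,d\mu^\tau_{a,b}.$$

The quantity $\mathcal V(F;U)$ increases with $U$.

Let $\ell$ denote length. We write $\gamma\sim_h\gamma'$ if the two paths are homotopic, with fixed ends, through paths of length at most $h$. In each class $\alpha$ choose a shortest geodesic $g_\alpha$. For rectifiable $\gamma\in\alpha$ put $\operatorname{ht}(\gamma)=\inf\{h:\gamma\sim_hg_\alpha\}$, and define

$$\mathrm{FL}_\alpha(L)=\sup\operatorname{ht}(\gamma),\qquad B_\alpha(L)=\sup\{\operatorname{ht}(\gamma)^2-\ell(\gamma)^2\}. \tag{2.3}$$

Both suprema are over $\gamma\in\alpha$ with $\ell(\gamma)\le L$. They are finite by parts 2 and 3 of the next lemma.

LEMMA 2.1. 1. *If $c_0,c_1\in\mathcal H(h)$ and $c_0\sim_hc_1$, then $c_0$ and $c_1$ are joined by a continuous arc in $\mathcal H(h)$.*

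2. *If $c_0,c_1\in\Omega_{a,b}$ have length at most $h$ and $d_\infty(c_0,c_1)\le\rho$ with $\rho$ small, then $c_0\sim_{(1+C\rho)h}c_1$.*

3. *For $h\ge1$, a $\rho$-separated subset of $\mathcal H(h)$ has at most $\exp(C_\rho h\log 2h)$ elements.*

4. *If $M$ is simply connected, there is $h_0$ such that $\operatorname{ht}(\gamma)\le\ell(\gamma)+h_0$ for all paths and all end points.*

PROOF. 1. Replace the paths of the homotopy by geodesic polygons inscribed at a common fine partition, and give these constant speed. This is an arc in $\mathcal H(h)$. Each $c_i$ is joined to its inscribed polygon by progressive straightening, which does not increase energy. That polygon is joined to its constant speed version by linear interpolation of the durations $t_j$ of its edges, and the energy $\sum\ell_j^2/t_j$ is convex in the durations.

2. Interpolate linearly in $\mathbb E$ and apply the nearest point projection onto $M$.

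3. A curve in $\mathcal H(h)$ has length at most $h$ and moves at most $\rho/10$ in time $(\rho/10h)^2$. So it is at distance less than $\rho/2$ from a step function with values in a fixed finite net and with at most $C_\rho h$ jumps, located on a grid of that mesh. Count these step functions.

4. We follow [21]. Constant speed loops of length at most $2\operatorname{diam}M+2$ form a compact set. Each contracts through loops of bounded length. By the interpolation in part 2 and conjugation with a short segment, the bound is locally uniform. Hence there is $h_0$ such that any two paths with the same ends and length at most $\operatorname{diam}M+1$ are related by $\sim_{h_0}$. Now repeatedly replace a subarc of $\gamma$ of length $\operatorname{diam}M+1$ by a minimal geodesic. □

LEMMA 2.2. *For $\varepsilon,\rho>0$ and all $\tau,a,b$ and $R\ge0$,*

$$\mu^\tau_{a,b}\big(d_\infty(\gamma,\mathcal H(R))\ge\rho\big)\le C_{\varepsilon,\rho}\exp\Big\{-\frac{R^2-\varepsilon(1+R^2)}{2\tau}\Big\}.$$

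PROOF. Divide $[0,1]$ into $m$ intervals $J_i$ of small length $\eta=1/m$. Constants $C'$ may depend on $m$ and $\rho$. Let $S_i(\gamma)$ be the infimum of $\int_{J_i}|\dot c|^2$ over curves on $J_i$ which have the same ends as $\gamma|_{J_i}$ and stay within $\rho/2$ of it. We claim that for the unpinned motion, started from any point at either end of $J_i$,

$$E\exp\{(1-3\eta)S_i/2\tau\}\le C'e^{\eta^2/\tau}. \tag{2.4}$$

Take a small $r=r(m,\rho)$. On the time scale of $\Delta/2$, let $t_1,t_2,\dots$ be the times needed for successive displacements by $r$. By (2.1) and the strong Markov property, $P(t_j\le t\,|\,\text{past})\le C'e^{-(1-\eta)r^2/2t}$. So, by Hölder's inequality, for large $A$,

$$E[\exp\{(1-2\eta)r^2/2t_j-At_j\}\,|\,\text{past}]\le\tfrac12.$$

Let $\Sigma$ be the sum of $r^2/t_j$ over the displacements completed by time $\tau\eta$. Summing over their number gives $Ee^{(1-2\eta)\Sigma/2}\le2e^{AT}$.

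The geodesic polygon through the successive positions, held constant after the last one, has energy integral $\tau\Sigma$ on $J_i$. Correct its end point by the flow of a vector field of $C^1$ norm at most $Cr$, run for unit time across $J_i$. This gives $\sqrt{S_i}\le e^{Cr}\sqrt{\tau\Sigma}+Cr\sqrt m$. For small $r$ we get $S_i\le(1+\eta)\tau\Sigma+\eta^2$, which proves (2.4).

On the event in the lemma $\sum S_i\ge R^2$, so $\sum_{i\ne j}S_i\ge(1-\eta)R^2$ for some $j$. Bound the heat kernel across $J_j$ by $C'\tau^{-d/2}$. The remaining pieces are then two unpinned motions, started from $a$ and from $b$. By (2.4), the event has measure at most $C'\tau^{-d/2}e^{\eta/\tau}e^{-(1-4\eta)R^2/2\tau}$. Take $\eta$ small. □

LEMMA 2.3. *Let $v\in T_aM$ be a unit vector and $h(s)=(1-2s)_+v$. There is a random variable $Y$ with $E^\tau_{a,b}Y^4\le e^{C/\tau}$ such that, for cylindrical $F$,*

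$$\nabla_vE^\tau_{a,b}F=E^\tau_{a,b}D_hF-\operatorname{Cov}^\tau_{a,b}(F,Y).$$

*By time reversal the same holds at $b$.*

PROOF. For the unpinned motion, the Bismut–Driver formula [17] reads $\nabla_vE_aG=E_a[D_hG-GY]$. Here $Y=\tau^{-1/2}\int_0^{1/2}\langle\dot h+\frac\tau2\operatorname{Ric}h,d\mathbf w\rangle$ and $\mathbf w$ is the driving Brownian motion. Apply it to $G=Fp_{\tau(1-t)}(\gamma(t),b)$ with $t$ close to 1, do the same with $F=1$, and divide. The moment bound holds because the bridge has density at most $e^{C/\tau}$ up to time $1/2$. □

**3. PI on tubes and their unions.** We first treat a tube around a geodesic polygon whose velocity is close to a step function $q$. Let $[q]$ denote the sum of the norms of the successive values of $q$.

LEMMA 3.1. *Let $0<\rho\le r_0$ and $0<\sigma<1$. Let $c$ be a geodesic polygon which is constant on $[1-\sigma,1]$, with $c(0)=a$ and $d(c(1),b)<\rho$. Let $q:[0,1]\to\mathbb E$ be a step function vanishing on $[1-\sigma,1]$. Put*

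$$\Lambda=\frac1\sigma\exp\Big\{C(\|q\|+\rho^{-2})+\frac C\tau\Big(\|\dot c-q\|^2+\rho\|q\|^2+\rho[q]+\frac{\rho^2}\sigma\Big)\Big\}.$$

*Then, for a suitable $C$,*

$$\mathcal V(F;U_\rho(c))\le\Lambda\int_{U_{2\rho}(c)}|DF|^2d\mu,\qquad\mu(U_{2\rho}(c))\ge\Lambda^{-1}e^{-\|\dot c\|^2/2\tau}.$$

PROOF. We construct a probability $Q$ on $U_{2\rho}(c)$ which is comparable with $\mu$ and satisfies PI. The constant in $\Lambda$ may increase from line to line.

*Step 1. A diffusion in the tube.* Let $s_*=1-\sigma$ and

$$\psi(s,z)=\langle q(s),z\rangle\quad(s<s_*),\qquad\psi(s,z)=\tau\log p_{\tau(1-s)}(z,b)\quad(s\ge s_*).$$

Fix smooth nondecreasing functions $\varphi_0,W_0$ on $[0,2)$, with $\varphi_0$ convex. We require $\varphi_0=0$ and $W_0=1$ on $[0,1]$, and $\varphi_0'(t)=3/(2-t)$ and $W_0(t)=(2-t)^{-2}$ on $[\frac32,2)$. With $r=d(z,c(s))$, set $\varphi=\varphi_0(r/\rho)$, $W=\rho^{-2}W_0(r/\rho)$ and

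$$\mathcal L_0=\partial_s+\tfrac\tau2\Delta+\nabla\psi\cdot\nabla,\qquad\mathcal L=\mathcal L_0-\tau\nabla\varphi\cdot\nabla.$$

For $\rho\le r<2\rho$ we have

$$\mathcal L_0r\le e(s):=|\dot c-q|+C\rho|q|+C\tau/\rho.$$

Indeed, $\Delta r\le C/\rho$. For $s<s_*$, let $\nu$ be the unit vector at $c(s)$ pointing to $z$. Then $\partial_sr=-\langle\dot c,\nu\rangle$, and $\nabla\psi\cdot\nabla r\le\langle q,\nu\rangle+C\rho|q|$ because $|\operatorname{Hess}\psi|\le C|q|$. For $s>s_*$, (2.2) shows that $\nabla\psi$ points toward $b$ up to an error $O(\tau)$. The convex function $r$ decreases in that direction, since $r(b)<\rho$.

With $\beta=Ce(s)^2/\tau$, it follows that throughout the tube

$$\mathcal L_0\varphi-\tfrac\tau2|\nabla\varphi|^2\le\beta,\qquad\mathcal LW\le\beta W-2\tau W^2. \tag{3.1}$$

For $r\le3\rho/2$ this uses only $\tau/\rho\le e(s)$. For $u=2\rho-r\le\rho/2$, the left-hand sides are at most $3e(s)u^{-1}-3\tau u^{-2}$ and $2e(s)u^{-3}-3\tau u^{-4}$, and we complete the square. Note that $\exp\int_0^1\beta\le\Lambda$.

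Let $X$ be the $\mathcal L$-diffusion started at $a$, with law $Q$. By (3.1), $W(s,X_s)\exp(-\int_0^s\beta)$ is a positive supermartingale. Hence $Q(\sup_{s<1}W>n)=O(1/n)$. Thus $X$ stays away from the boundary of the tube, and $\sup_{s<1}W^{1/2}$ is integrable.

*Step 2. Comparison of measures.* By Girsanov's theorem, the density of $Q$ with respect to $\mu$ up to time $s\in(s_*,1)$ is $RZ_s$ on paths which have stayed in the tube, and zero elsewhere. Here

$$R=\frac{\exp\{S(\gamma)/\tau-\frac12\int_0^{s_*}\Delta\psi\}}{p_{\tau\sigma}(\gamma(s_*),b)},\qquad S(\gamma)=\int_0^{s_*}\langle q,d\gamma\rangle-\frac12\int_0^{s_*}|\nabla\psi|^2,$$

$$Z_s=\exp\Big\{-\varphi(s,\gamma(s))+\int_0^s\big(\mathcal L_0\varphi-\tfrac\tau2|\nabla\varphi|^2\big)\Big\}.$$

The first integral in $S$ is a finite sum. So $|S(\gamma)-S(c)|\le C\rho([q]+\|q\|^2)$ on $U_{2\rho}(c)$, and also $S(c)\le\frac12\|\dot c\|^2$. Let $R_+$ and $R_-$ be the supremum and infimum of $R$ on this set. By (2.2),

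$$R_+\le\Lambda R_-,\qquad R_+\le\Lambda e^{\|\dot c\|^2/2\tau}. \tag{3.2}$$

Moreover $Z_s\le\Lambda$, and $Z_s=1$ on $U_\rho(c)$. Letting $s\to1$, we see that $Q$ is carried by $U_{2\rho}(c)$ and

$$Q\le\Lambda R_+\,\mu,\qquad Q\ge R_-\,\mu\quad\text{on }U_\rho(c). \tag{3.3}$$

This proves the second assertion.

*Step 3. Martingale representation.* Let $A_s$ be the tensor $\frac\tau2\operatorname{Ric}-\operatorname{Hess}\psi+\tau\operatorname{Hess}\varphi$ at $(s,X_s)$, read in the parallel frame. Put $\lambda(s)=1_{\{s\ge s_*\}}/(1-s)$ and $\zeta=C(1+|q|)$. Since $0\le\operatorname{Hess}\varphi\le CW$, (2.2) gives

$$A\ge\tfrac34\lambda-\zeta,\qquad|A|\le2\lambda+\zeta+C\tau W. \tag{3.4}$$

Let $\partial_t\Phi(t,s)=-A_t\Phi(t,s)$ with $\Phi(s,s)=I$. Then $|\Phi|\le\exp\int_0^1\zeta$.

Consider a time interval, ending at $t<1$, on which the coefficients are smooth. Let $g$ be smooth with bounded gradient on the section of the tube at $t$, and put $G(s,z)=E_{s,z}g(X_t)$. Then $\mathcal LG=0$. By the Itô and Weitzenböck formulas, $\Phi(s,0)^*/\!/_s^{-1}\nabla G(s,X_s)$ is a local martingale. At distance $u$ from the boundary the drift is $O(1/u)$. The interior parabolic gradient estimate, in cylinders of radius comparable with $u$, therefore gives $|\nabla G|=O(W^{1/2})$ up to time $t$. By Step 1, the local martingale is a martingale. Hence

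$$/\!/_s^{-1}\nabla G(s,X_s)=E[\Phi(t,s)^*/\!/_t^{-1}\nabla g(X_t)\,|\,\mathcal F_s].$$

Let $F=f(\gamma(t_1),\dots,\gamma(t_m))$ with $t_j<1$. Backward induction over the $t_j$ and the break points of $c$ and $q$ gives

$$F-E_QF=\sqrt\tau\int_0^1\langle k,d\mathbf w\rangle,\qquad k_s=\sum_{t_j>s}E_Q[\Phi(t_j,s)^*/\!/_{t_j}^{-1}\nabla_jf\,|\,\mathcal F_s].$$

Define $h$ by $\dot h=k-Ah$ and $h(0)=0$. Since $k$ vanishes near 1, (3.4) gives $h(1)=0$. Since $k$ is adapted,

$$\tau^{-1}\operatorname{Var}_Q(F)=E_Q\|k\|^2=E_QD_hF. \tag{3.5}$$

*Step 4. The energy of $h$.* We have $\sup|h|\le\|k\|\exp\int_0^1\zeta$. On $[s_*,1)$, by (3.4),

$$\frac d{ds}(\lambda|h|^2)\le-\tfrac12\lambda^2|h|^2+2\lambda|h|(|k|+C|h|)\le-\tfrac14\lambda^2|h|^2+4(|k|+C|h|)^2.$$

Hence $\|\lambda h\|^2+\|\zeta h\|^2\le\Lambda\|k\|^2$. By (3.1) and (3.4), the drift of $\tau W|h|^2$ is at most

$$(\beta+2\zeta)\,\tau W|h|^2-\tau^2W^2|h|^2+|k|^2.$$

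An integrating factor, localization and Fatou's lemma give $E_Q\|\tau Wh\|^2\le\Lambda E_Q\|k\|^2$. Therefore $E_Q\|\dot h\|^2\le\Lambda E_Q\|k\|^2$. By (3.5) and the Schwarz inequality, $\operatorname{Var}_Q(F)\le\Lambda E_Q|DF|^2$. The first assertion now follows from (3.2) and (3.3). □

A curve of large energy may oscillate at many scales. We choose the radius of the tube at a scale which carries little of this energy.

LEMMA 3.2. *Let $\varepsilon>0$. There is $\rho_\varepsilon\in(0,r_0)$ such that, for all $\tau,a,b$, all $h\ge1$, all $c\in\mathcal H(h)$ and all $\rho>0$,*

$$\mathcal V(F;U_{\rho_\varepsilon}(c))\le C_\varepsilon e^{\varepsilon h^2/\tau}\int_\alpha|DF|^2d\mu,\qquad\mu(U_\rho(c))\ge C_{\varepsilon,\rho}^{-1}e^{-\varepsilon h^2/\tau}e^{-\|\dot c\|^2/2\tau}.$$

*Here $\alpha$ is the class of $c$.*

PROOF. Let $m$ be a large integer and $f=|\dot c|+h$. Then $h\le\int f\le\|f\|\le2h$. For $k\ge1$, divide $[0,1]$ into $\lceil h\rceil m^k$ intervals, on each of which $f$ has the same integral $u_k$. These partitions are nested, $u_{k+1}=u_k/m$, and $\frac12m^{-k}\le u_k\le2m^{-k}$.

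Let $q_k$ be the conditional expectation of $\dot c\in L^2([0,1];\mathbb E)$ with respect to the $k$th partition. Since $u_k^2/|I|\le\int_If^2$ on each of its intervals,

$$[q_k]\le\sum_Iu_k/|I|\le4h^2/u_k,\qquad\sum_k\|q_{k+1}-q_k\|^2\le h^2.$$

Let $I_k$ be the last interval of the $k$th partition. The integral of $f$ over $I_k\setminus I_{k+1}$ is at least $u_k/2$, so $\sum_ku_k^2/|I_k|\le4\|f\|^2\le16h^2$. Hence for some $k\le m$,

$$\|q_{k+1}-q_k\|^2+u_{k+1}^2/|I_{k+1}|\le17h^2/m.$$

Let $\tilde c$ be the polygon inscribed in $c$ at the $(k+1)$st partition, but held constant on $I_{k+1}$. Put $\sigma=|I_{k+1}|$, $\rho'=4u_{k+1}$ and $q=q_k1_{[0,1-\sigma)}$. Then $d_\infty(c,\tilde c)\le\rho'/2$, and $\tilde c$ has no more energy than $c$. On $[0,1-\sigma]$ its velocity differs from $q_{k+1}$ by at most $C\rho'h$ in $L^2$. Lemma 3.1 therefore applies to $\tilde c,q,\rho',\sigma$ with

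$$\Lambda\le C_mh^2\exp\{Ch+Ch^2/(m\tau)\}.$$

We have $U_{\rho'/2}(c)\subset U_{\rho'}(\tilde c)$, $U_{2\rho'}(\tilde c)\subset U_{3\rho'}(c)$ and $2m^{-m-1}\le\rho'\le8m^{-2}$. The first assertion follows for large $m$, with $\rho_\varepsilon=m^{-m-1}$. For the second, also take $24m^{-2}\le\rho$. □

We now pass to a connected union of tubes, as in [3], keeping track of the measures of the overlaps.

LEMMA 3.3. *For $\varepsilon>0$ there is $\rho>0$ with the following property. Let $\alpha\subset\Omega_{a,b}$ be a class, $K\ge\ell(g_\alpha)$, $B=B_\alpha(K)+1$ and $V=\{\gamma\in\alpha:d_\infty(\gamma,\mathcal H(K))<\rho\}$. Then*

$$\mathcal V(F;V)\le C_\varepsilon\exp\Big\{\frac{B+\varepsilon(K^2+B)}{2\tau}\Big\}\int_\alpha|DF|^2d\mu.$$

PROOF. Put $h^2=K^2+B$, $\rho=\rho_\varepsilon/3$, $\Lambda=C_\varepsilon e^{\varepsilon h^2/\tau}$ and $\mathcal D=\int_\alpha|DF|^2d\mu$. Take a maximal $\rho$-separated set $\{c_i\}$ in $\mathcal H(h)\cap\alpha$, with $c_0=g_\alpha$. By Lemma 2.1.3 it has at most $\Lambda$ elements. Let $m_i$ be the mean of $F$ on $U_i=U_{3\rho}(c_i)$. Lemma 3.2 gives $\int_{U_i}(F-m_i)^2d\mu\le\Lambda\mathcal D$.

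If $c\in\mathcal H(h)$ is within $\rho$ of both $c_i$ and $c_j$, then $U_\rho(c)\subset U_i\cap U_j$. By Lemma 3.2 again,

$$(m_i-m_j)^2\le4\Lambda^2e^{\|\dot c\|^2/2\tau}\mathcal D.$$

Let $R\le K$ and $c\in\mathcal H(R)\cap\alpha$. By (2.3) and Lemma 2.1.1, an arc in $\mathcal H(\sqrt{R^2+B})$ joins $c$ to $g_\alpha$. Follow it by a chain of balls $U_\rho(c_i)$ without repetition. We obtain

$$(m_i-m_0)^2\le4\Lambda^4e^{(R^2+B)/2\tau}\mathcal D\qquad\text{if }d_\infty(c,c_i)<\rho. \tag{3.6}$$

Let $J=\lceil1/\varepsilon\rceil$ and $R_j^2=jK^2/J$. Put $V_0=\varnothing$, and for $1\le j\le J$ define $V_j$ like $V$, with $R_j$ in place of $K$. By Lemma 2.2 and (2.1), $\mu(V_j\setminus V_{j-1})\le\Lambda e^{-R_{j-1}^2/2\tau}$. The set $V_j$ is covered by those $U_i$ for which (3.6) holds with $R=R_j$. Therefore

$$\int_{V_j\setminus V_{j-1}}(F-m_0)^2d\mu\le\big(2\Lambda^2+8\Lambda^5e^{(B+\varepsilon K^2)/2\tau}\big)\mathcal D.$$

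Sum over $j$ and replace $\varepsilon$ by $\varepsilon/11$. □

**4. WPI on simply connected manifolds.** In this section $M$ is simply connected. We write $\xi_{x,y}$ and $B_{x,y}$, and denote their suprema over $x,y$ by $\bar\xi$ and $\bar B$. Define

$$\Gamma=\lim_{L\to\infty}\sup\{\operatorname{ht}(\gamma)-\ell(\gamma):\ell(\gamma)\ge L\},\qquad v(\delta)=\sqrt{2T^{-1}\log(1/\delta)},$$

where the end points of $\gamma$ are arbitrary. By Lemma 2.1.4,

$$\Gamma\le h_0,\qquad\limsup_{K\to\infty}\bar B(K)/2K\le\Gamma. \tag{4.1}$$

For paths of length $L$ the barrier is thus $O(L)$, which is smaller than the error $\varepsilon L^2$ in Lemma 3.3. We avoid this error by applying that lemma in a short window only.

LEMMA 4.1. *For all large $K$ and all integers $N\ge N(K)$,*

$$\bar\xi\big(e^{-(K^2-2)N^2/2T}\big)\le e^{(\bar B(K)+C)N/2T},$$

*where $C$ does not depend on $K$.*

PROOF. Let $\tau=T/N$. By Lemmas 3.3 and 2.2, with $\varepsilon$ depending on $K$, there are sets $V_{a,b}\subset\Omega_{a,b}$ such that, for large $N$ and all $a,b$,

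$$\mathcal V(F;V_{a,b})\le\Lambda\int|DF|^2d\mu^\tau_{a,b},\qquad\mu^\tau_{a,b}(V_{a,b}^c)\le C_Ke^{-(K^2-1)/2\tau}. \tag{4.2}$$

Here $\Lambda=e^{(\bar B(K)+3)/2\tau}$. Thus $\pi:=\sup_{a,b}P^\tau_{a,b}(V^c_{a,b})\le e^{(C-K^2/2)/\tau}\le\frac12$.

Work under $P=P^T_{x,y}$. Given the path outside the window $J_k=[(k-1)/N,k/N]$, the path inside, rescaled to $[0,1]$, has law $P^\tau_{a,b}$. Here $a,b$ are the positions at the ends of $J_k$. Let $A_k$ be the event that the rescaled path belongs to $V_{a,b}$. By the Markov property and (4.2), for large $N$,

$$8P\Big(\bigcap_{k=1}^NA_k^c\Big)\le C_K^Ne^{-(K^2-1)N/2\tau}\le e^{-(K^2-2)N^2/2T}=:\delta. \tag{4.3}$$

Fix $k$. Let $E'$ and $\operatorname{Var}'$ be conditional on the path outside $J_k$, and put $G=E'F$. The conditional mean $m$ of $F$ on $A_k$ satisfies $(m-G)^2\le4\pi\operatorname{Var}'F$, because $E'[(F-G)1_{A_k}]=-E'[(F-G)1_{A_k^c}]$. Rescaling multiplies a squared gradient by $N$. Hence (4.2) gives

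$$E'[(F-G)^21_{A_k}]\le N\Lambda E'|DF|^2+4\pi\operatorname{Var}'F. \tag{4.4}$$

The two outer pieces are paths started from $x$ and, backward, from $y$. Relative to two independent unpinned motions, their law has density $p_\tau(a,b)/p_T(x,y)\in[e^{-C/\tau},e^{C/\tau}]$. Fang's theorem [13, 6] gives PI for unpinned motions of duration at most $T$, with a uniform constant. Consequently

$$\operatorname{Var}(G)\le e^{C/\tau}E|D^{\rm out}G|^2,$$

where $D^{\rm out}$ uses variations of the outer pieces which are free at the ends of $J_k$.

Extend such a variation of norm one into $J_k$ as in Lemma 2.3. The extension has squared norm at most $1+4N$. The covariance terms in that lemma satisfy

$$\operatorname{Cov}'(F,Y)^2\le2E'[(F-G)^21_{A_k}]\,E'Y^2+2\operatorname{Var}'(F)\,(\pi E'Y^4)^{1/2}.$$

Together with (4.4), this yields $\operatorname{Var}(G)\le e^{C/\tau}(\Lambda\mathcal E(F)+\sqrt\pi\operatorname{Var}F)$. By (4.4) again, $E[(F-EF)^21_{A_k}]$ obeys a bound of the same form. Summing over $k$ and using (4.3), we get

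$$\operatorname{Var}F\le e^{C/\tau}\big(\Lambda\mathcal E(F)+\sqrt\pi\operatorname{Var}F\big)+\tfrac\delta2\|F\|_\infty^2.$$

Here $C$ does not depend on $K$. For large $K$ we thus have $e^{C/\tau}\sqrt\pi\le\frac12$, and the variance on the right is absorbed. □

For lower bounds we use the following consequence of (1.1):

$$P(F\ne0)\le\tfrac12,\quad\delta\|F\|_\infty^2\le\tfrac14EF^2\quad\Longrightarrow\quad\xi(\delta)\ge\frac{EF^2}{4\mathcal E(F)}. \tag{4.5}$$

LEMMA 4.2. *There is $C$ depending only on $M$ such that, for $T\le1$,*

$$\liminf_{\delta\to0}\frac{\log\bar\xi(\delta)}{v(\delta)}\ge\Gamma-CT\log(e/T).$$

PROOF. In this proof $C$ does not depend on $T$. We may assume $\Gamma>0$. Take $0<\Gamma''<\Gamma'<\Gamma$.

For each large $L$ there is a path $\gamma$ of length exactly $L$ with $\operatorname{ht}(\gamma)>L+\Gamma'$. To see this, take a subarc of length $L\ge\operatorname{diam}M+h_0$ of a longer path for which $\operatorname{ht}-\ell>\Gamma'$. Deforming the subarc to a minimal geodesic shortens the whole path by at least $h_0$. By Lemma 2.1.4, the value of $\operatorname{ht}-\ell$ for the subarc is therefore at least that for the whole path. The same lemma shows that

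$$\gamma'\sim_{L+\Gamma'}\gamma\quad\Longrightarrow\quad\ell(\gamma')\ge L-h_0. \tag{4.6}$$

Let $z_0=x$ and $z_n=y$ be the ends of $\gamma$, where $n=\lceil L/\theta\rceil$ and $\theta$ is a small constant depending on $M$. For $z\in M^{n-1}$ put $d_i=d(z_{i-1},z_i)$ and $\mathsf e(z)=(n\sum d_i^2)^{1/2}$. Let $O$ be the component of $\{\mathsf e<L+\Gamma',\ \max d_i<r_0\}$ containing the points which divide $\gamma$ into equal arcs. By (4.6), on $O$,

$$L-h_0\le\sum d_i\le\mathsf e\le L+h_0.$$

So the oscillation of $\sum d_i^2$ on $O$ is at most $4h_0\theta$. Also $\sum(d_i-\bar d)^2\le4h_0\theta$, where $\bar d\le2\theta$ is the mean step. For small $\theta$, all steps are therefore at most $r_0/4$, and $\mathsf e=L+\Gamma'$ on $\partial O$.

We next bound the volume of $O$. Let $a_i=\exp_{z_i}^{-1}z_{i-1}+\exp_{z_i}^{-1}z_{i+1}$. Move all vertices of one parity to $\exp_{z_i}(ta_i)$, $0\le t\le\frac14$. This stays in $O$. By the Hessian bound, it lowers $\sum d_i^2$ by at least $\frac14\sum|a_i|^2$, where the sum is over that parity. Hence $\sum|a_i|^2\le32h_0\theta$ on $O$. Integrating $\exp(-n\sum_{i\le n-2}|a_i|^2)$ successively in $z_{n-1},\dots,z_2$ gives $\operatorname{vol}(O)\le C^nn^{-dn/2}$. Regard $z_i$ as the position of the bridge at time $i/n$. By (2.2),

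$$\mu^T_{x,y}(O\cap\{\mathsf e\ge t\})\le(C/T)^{dn/2}e^{-t^2/2T}. \tag{4.7}$$

The function $\mathsf e$ has a minimum point $z^*$ in $O$, and $\mathsf e(z^*)\le L$. By Taylor's formula, $\mathsf e^2\le L^2+CTn\le(L+C_1T)^2$ on the box $\max d(z_i,z_i^*)\le\sqrt{T/n}$, with $C_1$ depending only on $M$. If $\Gamma\le C_1T$ there is nothing to prove, so assume $\Gamma''\ge C_1T$. The box then lies in $O\cap\{\mathsf e\le L+\Gamma''\}$, and by (2.2) it has measure at least $e^{-L^2/2T-Cn}$.

Let $F=1_O\,\chi(\mathsf e-L)$, where the smooth cutoff $\chi$ equals 1 below $\Gamma''$ and 0 near $\Gamma'$. Then $|DF|=O(n)$. By (4.7), $P(O)\to0$, and (4.5) gives

$$\log\xi_{x,y}(e^{-L^2/2T-CL})\ge L\Gamma''/T-CL\log(e/T)$$

for large $L$. Let $L\to\infty$ and then $\Gamma''\to\Gamma$. □

The error $T\log(e/T)$ comes from fluctuations along the whole path. Near a suitable closed geodesic it can be removed by a local comparison of Peierls type.

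By a *neck* we mean a simple closed unit speed geodesic $c$, an open set $Z\supset c$ and a closed one-form $\omega$ defined near $\bar Z$, such that

$$\omega(\dot c)=1,\qquad|\omega|\le1\text{ on }\bar Z,\qquad|\omega|<1\text{ on }Z\setminus c.$$

Let $\kappa$ be the infimum of $\ell(\gamma)-\int_\gamma\omega$ over paths in $\bar Z$ which have both ends on $c$ and meet $\partial Z$. Such paths cross a compact shell in $Z\setminus c$, so $\kappa>0$.

LEMMA 4.3. *If $x,y$ lie on the geodesic of a neck, then for every $T$,*

$$\liminf_{\delta\to0}\frac{\log\xi_{x,y}(\delta)}{v(\delta)}\ge\kappa.$$

PROOF. Fix a small $\eta>0$. Choose $r\le\min(\eta,r_0)$ with $d(c,\partial Z)>4r$, and then $\theta<r/4$ with $(r/2-\theta)^2\ge2\theta\kappa$. We let $n\to\infty$, with $L=n\theta$ and $v=L/T$.

Call a pair $(a,b)$ admissible if $d(a,b)\le r$ and both points are at distance at least $2r$ from $Z^c$. Let $\omega(a,b)$ be the integral of $\omega$ along the minimal segment. For admissible pairs define an action and a kernel by

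$$A(a,b)=d(a,b)-\omega(a,b)+\frac{(d(a,b)-\theta)^2}{2\theta},$$

$$k(a,b)=p_{T/n}(a,b)\,e^{v(\omega(a,b)-\theta/2)}=e^{-v(A(a,b)+o(1))}.$$

The error is uniform by (2.1). Put $k=0$ on other pairs. Let $\nu$ be the measure $\prod_{i=1}^nk(z_{i-1},z_i)\,dz$ with $z_0=x$, $z_n=y$, and let $|\nu|$ be its mass. The action is nonnegative and vanishes only for segments of $c$.

Any two points of $c$ are joined by $m$ equal forward steps along $c$ whose size differs from $\theta$ by at most $\ell(c)/m$. The total action is at most $\ell(c)^2/(2\theta m)$. So we can fix $m_0$ and $\varepsilon<r/4$ such that, for $m\ge m_0$, any two points $a,b$ of $c^\varepsilon=\{d(\cdot,c)<\varepsilon\}$ are joined by $m$ steps of total action at most $2\eta$. Integrating over balls of radius $1/v$ about the intermediate points, we bound the iterated kernel:

$$k^{(m)}(a,b)\ge e^{-v(2\eta+m\,o(1))},\qquad a,b\in c^\varepsilon,\ m\ge m_0. \tag{4.8}$$

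In particular $|\nu|=e^{o(vL)}$. Let $A_0>0$ be the minimum of $A(a,b)$ over admissible pairs with $b\notin c^\varepsilon$.

Call an index $i$ bad if $d(z_i,Z^c)\le3r$ or $d(z_{i-1},z_i)\ge r/2$. Given a bad $i$, let $j$ be the largest index at most $\max(i-m_0,0)$ with $z_j\in c^\varepsilon$. Let $l$ be the smallest index at least $\min(i+m_0,n)$ with $z_l\in c^\varepsilon$. Then $m=l-j\ge m_0$, and the action between $j$ and $l$ is at least

$$\max\{\kappa-10\eta,\ A_0(m-2m_0)\}.$$

The second bound counts vertices outside $c^\varepsilon$. The first follows from the choice of $\theta$ if there is a long step. Otherwise, join the ends of the polygon to $c$, insert a round trip from $z_i$ to $\partial Z$, and use the definition of $\kappa$.

Compare this with (4.8). For fixed $i,j,l,z_j,z_l$, the weight of all such blocks is at most $e^{-v(\kappa-13\eta)}k^{(m)}(z_j,z_l)$ when $n$ is large. This is uniform in $m$: use the first bound for bounded $m$ and the second for large $m$. Integrating over the remaining vertices gives

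$$\nu(\text{some index is bad})\le n^3e^{-v(\kappa-13\eta)}|\nu|. \tag{4.9}$$

Let $w=\sum\omega(z_{i-1},z_i)$. Since $\omega$ is closed, $w$ is locally constant on admissible sequences. By the Schwarz inequality the total action is at least $(w-L)^2/2L$. Hence $\nu(|w-L|>\eta L)=o(|\nu|)$.

Let $\chi(z)\in[0,1]$ be a product of smooth cutoffs, supported in the interior of the admissible set and equal to 1 where no index is bad. We may take $|D\chi|=O(n)$. With $z_i=\gamma(i/n)$, the function

$$F=\chi\,e^{v(w-L/2)/2}\,1_{\{|w-L|\le\eta L\}}$$

is smooth and cylindrical. For large $n$,

$$\int F^2d\mu\ge\tfrac12|\nu|,\qquad\|F\|_\infty^2\le e^{vL(1/2+\eta)},\qquad\mu(F\ne0)\le e^{-vL(1/2-\eta)}|\nu|.$$

By (4.9), $\int|DF|^2d\mu=O(n^5)\,e^{-v(\kappa-13\eta)}|\nu|$. So (4.5) gives $\xi_{x,y}(\delta_n)\ge e^{v(\kappa-14\eta)}$ for $\delta_n=e^{-vL(1/2+2\eta)}$. Since $v(\delta_n)=v\sqrt{1+4\eta}$ and $\xi$ is monotone, the lemma follows as $\eta\to0$. □

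**5. Main theorems.** The first theorem holds on every compact connected manifold.

THEOREM 5.1. *Let $\alpha$ be any homotopy class in $\Omega_{x,y}$, let $T>0$ and let $0<\varepsilon<1$. For all large $L$,*

$$(1-\varepsilon)B_\alpha((1-\varepsilon)L)-\varepsilon L^2\ \le\ 2T\log\xi_\alpha(e^{-L^2/2T})\ \le\ (1+\varepsilon)B_\alpha((1+\varepsilon)L)+\varepsilon L^2. \tag{5.1}$$

*In particular, in $[0,\infty]$,*

$$\limsup_{\delta\to0}\frac{\log\xi_\alpha(\delta)}{\log(1/\delta)}=\limsup_{L\to\infty}\frac{\mathrm{FL}_\alpha(L)^2}{L^2}-1. \tag{5.2}$$

PROOF. Let $\eta$ be small compared with $\varepsilon$. Apply Lemma 3.3 with $\tau=T$, $K=(1+\varepsilon)L$ and $\eta$ in place of $\varepsilon$. Subtracting from $F$ its mean on $V$, we have

$$\mu(\alpha)\operatorname{Var}(F)\le\mathcal V(F;V)+4\mu(\alpha\setminus V)\|F\|_\infty^2.$$

By Lemma 2.2, $\mu(\alpha\setminus V)=o(e^{-L^2/2T})$. This proves the upper bound.

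For the lower bound, take a constant speed path $c\in\alpha$ of length $l\le(1-\varepsilon)L$, and put $h=\operatorname{ht}(c)$. We must bound the middle term of (5.1) below by $(1-\varepsilon)(h^2-l^2)-\varepsilon L^2$. We may assume $h^2-l^2\ge\varepsilon L^2/2$, since $\log\xi_\alpha$ is bounded below. Then $R=(1-\eta)h\ge l$. Let

$$\mathcal K=\{c'\in\mathcal H(R)\cap\alpha:\operatorname{ht}(c')<h\}.$$

This set contains $g_\alpha$ but not $c$. By Lemma 2.1.2, there is $\rho$ depending only on $M$ and $\eta$ such that $\mathcal K$ is at distance at least $3\rho$ from $\mathcal H(R)\setminus\mathcal K$.

By equicontinuity of $\mathcal K$, the function $d_\infty(\gamma,\mathcal K)$ is the bounded pointwise limit of $\inf_{c'\in\mathcal K}\max_id(\gamma(i/n),c'(i/n))$. These are Lipschitz cylindrical functions whose partial gradients have norms summing to at most 1. Hence $d_\infty(\cdot,\mathcal K)$ is in the domain of $D$, with gradient bounded by 1.

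Let $F=\chi(d_\infty(\cdot,\mathcal K))$, where $\chi$ increases smoothly from 0 on $[0,\rho]$ to 1 on $[2\rho,\infty)$. Then $DF$ vanishes unless $d_\infty(\gamma,\mathcal H(R))\ge\rho$. Also $F=0$ on $U_\rho(g_\alpha)$ and $F=1$ on $U_\rho(c)$. By Lemmas 2.2 and 3.2,

$$\mathcal E(F)\le C_{\eta,\alpha}e^{-(1-\eta)R^2/2T},\qquad\operatorname{Var}(F)\ge P_\alpha(U_\rho(g_\alpha))P_\alpha(U_\rho(c))\ge C_{\eta,\alpha}^{-1}e^{-(l^2+\eta L^2)/2T}.$$

The last quantity exceeds $2e^{-L^2/2T}$ for large $L$. Thus (1.1) gives

$$2T\log\xi_\alpha(e^{-L^2/2T})\ge(1-\eta)^3h^2-l^2-\eta L^2-C_{\eta,\alpha}\ge(1-3\eta)(h^2-l^2)-5\eta L^2.$$

This proves (5.1). Finally, (5.2) follows from (5.1) and

$$0\le\mathrm{FL}_\alpha(L)^2-L^2\le B_\alpha(L)\le\sup_{\ell(g_\alpha)\le l\le L}\big(\mathrm{FL}_\alpha(l)^2-l^2\big).\qquad\square$$

THEOREM 5.2. *Let $M$ be simply connected.*

1. *For every $T>0$, uniformly in $x,y$,*
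$$\xi_{x,y}(\delta)\le\exp\Big\{(\Gamma+o(1))\sqrt{2T^{-1}\log(1/\delta)}\Big\}\qquad\text{as }\delta\to0.$$

2. *For $T\le1$, this uniform bound fails if $\Gamma$ is replaced by any number less than $\Gamma-CT\log(e/T)$, where $C$ depends only on $M$.*

3. *If $x,y$ lie on the geodesic of a neck, then for every $T>0$,*
$$0<\kappa\le\liminf_{\delta\to0}\frac{\log\xi_{x,y}(\delta)}{v(\delta)}\le\limsup_{\delta\to0}\frac{\log\xi_{x,y}(\delta)}{v(\delta)}\le\Gamma.$$

PROOF. By Lemma 4.1 and monotonicity, for large $K$,

$$\limsup_{\delta\to0}\frac{\log\bar\xi(\delta)}{v(\delta)}\le\frac{\bar B(K)+C}{2\sqrt{K^2-2}}.$$

Let $K\to\infty$ and use (4.1). This proves part 1. Parts 2 and 3 then follow from Lemmas 4.2 and 4.3. □

If $\pi_1(M)$ is finite, part 1 applies to each homotopy class after lifting to the universal cover.

COROLLARY 5.3. *Let $M$ be simply connected, let $S_t$ be the semigroup of $\mathcal E$, and put $\Theta(t)=\sup\{\operatorname{Var}(S_tF):\|F\|_\infty\le1\}$. For $\Gamma'>\Gamma$ and large $t$,*

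$$\Theta(t)\le\exp\{-T(\log t)^2/2\Gamma'^2\}.$$

*In the situation of Theorem 5.2.3, the reverse inequality holds with any $\kappa'\in(0,\kappa)$ in place of $\Gamma'$.*

PROOF. As in [22], (1.1) and Gronwall's lemma give $\Theta(t)\le e^{-2t/\xi(\delta)}+\delta$. Take $v(\delta)=(\log t)/\Gamma''$ with $\Gamma<\Gamma''<\Gamma'$. Conversely, $\operatorname{Var}F-\operatorname{Var}S_tF\le2t\mathcal E(F)$, so $\xi(\Theta(t))\le2t$. Now use Theorem 5.2.3. □

REMARK 5.4. We do not prove that $\Gamma$ is the exact constant for every metric at a fixed $T$. When $\Gamma=0$, Theorem 5.2 gives $\log\xi=o(v)$ and does not decide whether PI holds.

We close with some applications.

EXAMPLE 1. Let $\alpha$ be the class of contractible loops. Write $f\preceq g$ if $f(L)\le Cg(CL+C)+CL+C$. Bridson and Riley [5] proved that the Riemannian filling length is equivalent, in this sense, to Gromov's filling length function [14] of the group $\pi_1(M)$. By (5.2), a WPI with polynomial rate holds if and only if $\pi_1(M)$ has linear filling length. This property is thus independent of the metric and of $T$. There is a closed manifold with exponential filling length [5]. On it, (5.1) gives $\log\log\xi(\delta)\asymp\sqrt{\log(1/\delta)}$ for every metric.

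The filling length and the Dehn function of a finitely presented group bound each other recursively [5]. Hence $\xi(1/n)$ has a computable upper bound if and only if $\pi_1(M)$ has solvable word problem. Every finitely presented group is the fundamental group of a closed four-manifold. So there are closed four-manifolds on which, for every metric, $\xi$ is finite but has no computable bound.

EXAMPLE 2. Let $M$ be simply connected, and let $c$ be a simple closed geodesic along which all planes containing $\dot c$ have negative curvature. In Fermi coordinates $(s,y)$ we have $|ds|^2=1+K(\dot c,y)|y|^2+O(|y|^3)$, where $K$ is the sectional curvature. So $\omega=ds$ defines a neck on a thin tube. For loops based on $c$ we obtain $\log\xi(\delta)\asymp\sqrt{\log(1/\delta)}$ and $-\log\Theta(t)\asymp(\log t)^2$. This quantifies the phenomenon found by Eberle [10]. Every compact simply connected manifold of dimension at least two has such a metric: prescribe $\cosh^2|y|\,ds^2+dy^2$ near an embedded circle.

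EXAMPLE 3. Consider a dumbbell $dr^2+f(r)^2d\phi^2$ on $S^2$. We assume that $f$ is even, $f'>0$ on $(0,r_*)$, $f''(r_*)<0$, and $f'<0$ between $r_*$ and the pole. Put $f_0=f(0)$ and define $r_1>r_*$ by $f(r_1)=f_0$. Then, for $x,y$ on the circle $r=0$ and every $T>0$,

$$\lim_{\delta\to0}\frac{\log\xi_{x,y}(\delta)}{\sqrt{2T^{-1}\log(1/\delta)}}=\Gamma=\kappa_0:=2\int_0^{r_1}\sqrt{1-f_0^2/f(r)^2}\,dr. \tag{5.3}$$

The form $\omega=f_0\,d\phi$ defines a neck on $\{|r|<r_1\}$. There the Schwarz inequality gives

$$\sqrt{dr^2+f^2d\phi^2}-f_0\,d\phi\ge\sqrt{1-f_0^2/f^2}\;|dr|, \tag{5.4}$$

and the right-hand side is the infimum of the left over $d\phi$. So $\kappa\ge\kappa_0$. By Theorem 5.2.3, it remains to prove $\Gamma\le\kappa_0$.

Suppose $\kappa_0<\Gamma'<\Gamma$. The minimum points $z^*$ in the proof of Lemma 4.2 give arbitrarily long geodesics of index zero. By (4.6), a homotopy which adds at most $\Gamma'$ to their length cannot shorten them by more than $h_0$. A subsequence, centered at the midpoints, converges to a complete geodesic without conjugate points. Along it the Jacobi field $f\dot r$ vanishes identically or at most once. So $r$ is eventually monotone, and the geodesic approaches a critical parallel. This must be $r=0$, because the curvature at $\pm r_*$ is positive.

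Our geodesics therefore contain arcs that are arbitrarily $C^1$-close to arbitrarily many turns of the neck. Move such an arc onto the neck. Then pull out an excursion to a level just beyond $r_1$, along curves which almost realize equality in (5.4). The added length stays below $\Gamma'$. Finally, widen the top of the excursion along that parallel, where $f<f_0$. This shortens the path by an arbitrarily large amount, which is a contradiction.

EXAMPLE 4. Let $M$ be simply connected. Give the free loop space the probability proportional to $\int\mu^T_{x,x}\,dx$, and differentiate along periodic fields $/\!/h$ with squared norm $\|h\|^2+\|\dot h\|^2$. Decompose the variance by conditioning on $x=\gamma(0)$. By PI on $M$ and Lemma 2.3 at both ends, the variance of $E^T_{x,x}F$ is at most $C$ times the sum of the energy of $F$ and the mean conditional variance. Thus WPI holds with rate $C(1+\bar\xi(\delta/C))$, and Theorem 5.2.1 extends to free loops. The $L^2$-gradient form of the stochastic heat equation [23] dominates the form used here, so the same upper bound applies to it.
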